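# Fibered positive knots whose unknotting number exceeds their genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove Stoimenow's conjecture that $u=g$ for fibered positive knots, and show that the supremum of $u/g$ over these knots is exactly $2$. The genus $5n+2$ knots proposed as counterexamples by Kegel, Lewark, Manikandan, Misev, Mousseau and Silvero have unknotting number $7n+o(n)$. Both results follow from a general lower bound for closures of powers of a tangle, proved using singular instantons with small, varying holonomy.

## 1. Introduction

Write $u$ for the unknotting number and $g$ for the genus. Let $c^+(K)$ be the least number of positive double points of a smooth, normally immersed disc in $B^4$ bounded by $K$. Then $c^+\le u$.

**Previous results.** Rudolph showed that $u\ge g$ for positive knots, with equality for closures of positive braids [R]. Stoimenow conjectured equality for all fibered positive knots [Sto, Conjecture 4.1].

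Kegel, Lewark, Manikandan, Misev, Mousseau and Silvero [KLM] showed that three proofs for positive braids fail for fibered positive knots. They constructed fibered positive knots $\mathcal K_n$ with
$$g(\mathcal K_n)=5n+2\le u(\mathcal K_n)\le 7n+2,$$
and conjectured that $u(\mathcal K_n)=7n+2$. They checked by computer that one diagram of $\mathcal K_1$ needs nine crossing changes.

In 2026, Bode and Truöl [BT, Example 6.1] recorded a knot with $u>g$ in the larger class of T-positive knots, and still cited Stoimenow's statement as a conjecture. Among non-fibered knots, Daemi and Scaduto [DS2] showed that $c^+-g$ is unbounded, with lower bounds for $c^+/g$ approaching $2$.

**New results.**

**Theorem A.**

1. $7n-o(n)\le c^+(\mathcal K_n)\le u(\mathcal K_n)\le 7n+2$. In particular, $\mathcal K_n$ is a counterexample to Stoimenow's conjecture for every sufficiently large $n$.
2. Over nontrivial fibered positive knots, $\sup u/g=\sup c^+/g=2$.

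Thus, for large $n$, no diagram of $\mathcal K_n$ can be unknotted by $g$ crossing changes, and the conjectured formula for $u(\mathcal K_n)$ holds to leading order. We do not determine $u(\mathcal K_1)$ or give an explicit threshold for $n$.

A *tangle* will mean two disjoint arcs in $D^2\times[0,1]$, each oriented from the bottom to the top. It is *pure* if it preserves the order of the endpoints, and an *exchange tangle* otherwise. Tangles are multiplied by stacking, and $\widehat T$ denotes the closure. Let $w(T)$ be the sum of the signs of the crossings between the two different arcs.

**Theorem B.** If $T$ is an exchange tangle with $w(T)>0$, then
$$\liminf_{n\to\infty}\frac1n\,c^+\big(\widehat{T^{2n+1}}\big)\ \ge\ w(T).$$

**Corollary C.** For fixed odd $p>0$, the positive pretzel knot $P(p,\dots,p)$ with $2n+1$ columns has genus $n$, while $c^+$ and $u$ both equal $pn+o(n)$. Hence $u/g$ and $c^+/g$ are unbounded on positive alternating knots.

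Indeed, a column is an exchange tangle with $w=p$, and $u$ is at most half the crossing number.

**Method.** Bounding $c^+$ by the energy of a reducible singular instanton is an idea of Daemi and Scaduto [DS2], who use holonomy parameter $\alpha=1/4$. It builds on Fintushel–Stern [FS] and Kronheimer–Mrowka [KM1, KM2]. Echeverria [E] and Imori [I] developed the Floer theory for other rational $\alpha$, and [I] proposes using its Chern–Simons filtration. Varying $\alpha$ goes back to [KM1].

We add two ingredients. First, when $\alpha$ has order $1/n$, the flat connections depend to leading order only on $w(T)$. Second, a continuity argument in $\alpha$ shows that one particular moduli space stays nonempty. The analytic foundations that we quote are stated in Section 4.

## 2. Theorem B implies Theorem A

Let $\sigma$ be the tangle consisting of one positive crossing. Modulo the Conway skein relation, every tangle has the form $p+q\sigma$ with $p,q\in\mathbb Z[z]$, and $\sigma^2=1+z\sigma$. The closure of $p+q\sigma$ has Conway polynomial $q$.

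If $S$ is pure with linking number $\ell$, the Conway polynomials of $\widehat S$ and $\widehat{S\sigma}$ show that
$$S=p+q\sigma,\qquad p=1+O(z^2)\ \text{ even},\qquad q=\ell z+O(z^3)\ \text{ odd}.\tag{1}$$
For an exchange tangle $T$, the tangle $S=T^2$ is pure with $\ell=w(T)$. Expanding $S^nT$ to order $z^2$ gives the second Conway coefficient
$$a_2\big(\widehat{T^{2n+1}}\big)=\tfrac12w(T)^2n^2+O(n).\tag{2}$$

**Proof of Theorem A(1).** By construction, $\mathcal K_n=\widehat{T^{2n+1}}$ for a positive exchange tangle $T$. The genus and the upper bound are in [KLM, Proposition 5.3]. The proof of that proposition also computes the HOMFLYPT polynomial at $z=0$. In the usual normalization it is
$$P(v,0)=v^{14n+4}\big((3+6n)-(2+5n)v^2-nv^4\big).$$
The standard identity $\partial_v^2P(1,0)=-8a_2$ gives $a_2(\mathcal K_n)=(49n^2+37n+6)/2$. By (2), $w(T)=7$. Now apply Theorem B. ∎

**Proof of Theorem A(2).** A fibered positive knot has crossing number at most $4g$ [C, Corollary 5.1], so $u\le2g$. We construct examples approaching this bound.

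Draw two upward vertical lines, $P$ on the left and $Q$ on the right. A *rung* is a positive crossing between them. A *chord* is an arc in the plane with both ends on one line. To insert a chord, take the boundary of a thin neighbourhood of the arc as a new Seifert circle, and join it to the line by a positive crossing at each end.

A strand reaching a rung changes lines. A strand reaching one end of a chord resumes just above the other end. Both crossings of a chord involve the two strands that arrive at its ends.

For odd $m\ge3$, define $T_m$ using rungs $X_0,\dots,X_3$ and chords $d,e,c_1,\dots,c_m$. From bottom to top, their ends appear in the order
$$Q:\quad d^-\,X_0\,c_1^-\,X_1\,(c_2^-c_1^+)(c_3^-c_2^+)\cdots(c_m^-c_{m-1}^+)\,X_2\,c_m^+\,d^+\,X_3,$$
$$P:\quad X_0\,X_1\,e^-\,X_2\,X_3\,e^+.$$
Put $d$ and the odd-numbered $c_j$ to the right of $Q$, the even-numbered $c_j$ between the lines, and $e$ to the left of $P$. The chords and rungs are then disjoint.

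The strands starting on $P$ and on $Q$ arrive successively at
$$X_0,\ c_1^-,c_3^-,\dots,c_m^-,\ d^+,X_0,X_1,\ c_2^-,c_4^-,\dots,c_{m-1}^-,\ X_2,X_3$$
and at
$$d^-,X_3,e^+,X_2,\ c_m^+,c_{m-1}^+,\dots,c_1^+,\ X_1,e^-,$$
respectively. These lists exhaust the diagram, so $T_m$ is an exchange tangle. Its two strands cross each other at $X_1,X_2,X_3$, and twice at each of $d,c_1,\dots,c_m$. Thus $w(T_m)=2m+5$.

The closure of $T_m^{2n+1}$ is a positive diagram with $(2n+1)(2m+8)$ crossings and $(2n+1)(m+2)+2$ Seifert circles. Its Seifert surface is a Murasugi sum of the fiber of the torus link $T(2,8n+4)$ and one Hopf band for each chord. It is therefore a fiber [Sta], and $2g=(2n+1)(m+6)-1$. Theorem B gives
$$\liminf_{n\to\infty}\frac{c^+}{g}\ge\frac{2m+5}{m+6}.$$
Let $m\to\infty$. ∎

## 3. Representations with small holonomy

Fix a pure tangle $S$ with linking number $\ell>0$, and an integer $\tau\ge1$. Put
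$$J=\widehat{S^n\sigma},\qquad N=2\ell n,\qquad I=\Big[\frac1{8N},\frac\tau N\Big].$$
From now on $n$ is large, and constants in $O(\cdot)$ depend only on $S$ and $\tau$. We shall prove
$$c^+(J)\ \ge\ \Big(1-\frac1{4\tau}\Big)^2\ell n-O(1).\tag{3}$$
This implies Theorem B. Take $S=T^2$, note that a fixed number of crossing changes turns $T$ into $\sigma$, and let first $n$ and then $\tau$ tend to infinity.

Let $\operatorname{sig}(\alpha)$ be the Levine–Tristram signature of $J$ at $e^{4\pi i\alpha}$. Our convention gives the positive trefoil signature $-2$.

**Lemma 1.** The zeros of $\Delta_J(e^{4\pi i\alpha})$ in $(0,\tau/N]$ are simple. They are $\alpha_0<\dots<\alpha_{2\tau-1}$, where
$$N\alpha_r=\frac{2r+1}4+O(1/n).$$
The function $\operatorname{sig}$ vanishes before $\alpha_0$ and drops by $2$ at each $\alpha_r$.

*Proof.* Put $s=e^{2\pi i\alpha}$ and $z=s-s^{-1}$. The eigenvalues of $\sigma$ in the skein algebra are $s$ and $-s^{-1}$. By (1), those of $S$ are $Re^{\pm i\phi}$, where $R>0$ and $\phi=4\pi\ell\alpha+O(\alpha^2)$ are analytic in $\alpha$. Hence
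$$\nabla\big(\widehat{S^n\sigma^{\pm1}}\big)=R^n\,\frac{\cos(n\phi\pm2\pi\alpha)}{\cos 2\pi\alpha}.$$
Both phases vanish at $0$ and have derivative $2\pi N+O(1)$. This locates the zeros. It also shows that the zeros $\alpha_r'$ for $J'=\widehat{S^n\sigma^{-1}}$ satisfy $\alpha_r<\alpha_r'<\alpha_{r+1}$.

The knot $J'$ is obtained from $J$ by changing a positive crossing. So the signature of $J$ minus that of $J'$ is $0$ or $-2$, and it is $-2$ exactly when their Conway values have opposite signs. This happens on the intervals $(\alpha_r,\alpha_r')$. The signature of $J'$ does not jump at $\alpha_r$, so that of $J$ drops by $2$ there. ∎

We call the $\alpha_r$ *roots*. A representation $\pi_1(S^3\setminus J)\to SU(2)$ is *nondegenerate* if every infinitesimal deformation preserving the conjugacy class of the meridian is an infinitesimal conjugation.

**Lemma 2.** For $\alpha\in I$, consider the nonabelian representations sending the meridian to $e^{2\pi i\alpha}$. Up to conjugacy there is one, $\rho_r(\alpha)$, for each $r$ with $\alpha_r<\alpha$, and there are no others.

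Each $\rho_r(\alpha)$ is nondegenerate, varies smoothly with $\alpha$, and tends to the abelian representation as $\alpha\downarrow\alpha_r$. It sends the longitude to $e^{2\pi i\beta_r(\alpha)}$, where the continuous lift with $\beta_r(\alpha_r)=0$ satisfies
$$\beta_r(\alpha)=-\big(2+O(1/n)\big)N(\alpha-\alpha_r).\tag{4}$$

*Proof.* Identify $SU(2)$ with the unit quaternions. Label an arc by a unit imaginary quaternion $x$ if its meridian maps to $e^{2\pi\alpha x}$. Passing under an arc labelled $y$, at a crossing of sign $\pm1$, conjugates the label by $e^{\pm2\pi\alpha y}$.

*The action of $S$.* At $\alpha=0$, the Wirtinger equations of $S$ say that labels are constant along each strand. By compactness and the implicit function theorem, for small $\alpha$ the input labels $(x,y)$ determine all labels uniquely and smoothly. The same holds for infinitesimal deformations.

The output is $(\lambda_1x\lambda_1^{-1},\lambda_2y\lambda_2^{-1})$. Here $\lambda_j$ is the product of the conjugating elements along strand $j$, corrected by a power of its meridian to cancel its self-writhe. Thus
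$$\lambda_1=1+2\pi\ell\alpha y+O(\alpha^2),\qquad \lambda_2=1+2\pi\ell\alpha x+O(\alpha^2).\tag{5}$$

After conjugation we may assume
$$x=\cos\gamma\,\mathbf i+\sin\gamma\,\mathbf j,\qquad y=\cos\gamma\,\mathbf i-\sin\gamma\,\mathbf j,\qquad|\gamma|\le\pi/2.$$
The parameters $\gamma$ and $-\gamma$ give conjugate pairs. Put $a=e^{2\pi\alpha x}$ and $b=e^{2\pi\alpha y}$. Then $ab=e^{\Phi\xi}$, where $\xi$ is the unit vector along $\cos(2\pi\alpha)\mathbf i-\sin(2\pi\alpha)\sin\gamma\,\mathbf k$, and $\Phi=4\pi\alpha\cos\gamma+O(\alpha^2)$ is smooth.

Every tangle preserves the product $ab$, and hence the angle between the two labels. So for $0<|\gamma|<\pi/2$, the tangle $S$ rotates the pair about $\xi$ through an angle $\psi(\alpha,\gamma)$, with $\psi(0,\gamma)=0$.

This is the angle between the projections of $x$ and $\lambda_1x\lambda_1^{-1}$ to $\xi^\perp$. After division by $\sin\gamma$, both projections are smooth and nowhere zero. Therefore $\psi$ extends smoothly to $|\gamma|\le\pi/2$. With $h=e^{\psi\xi/2}$, we can write
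$$\lambda_1=he^{2\pi\eta_1x},\qquad\lambda_2=he^{2\pi\eta_2y}.$$
The functions $\psi,\eta_1,\eta_2$ are smooth and even in $\gamma$. Comparing with (5) and using $x+y=2\cos\gamma\,\mathbf i$ gives
$$\psi=8\pi\ell\alpha\cos\gamma+O(\alpha^2),\qquad\eta_j=-\ell\alpha+O(\alpha^2).$$

*Fixed points.* The crossing $\sigma$ acts by $(a,b)\mapsto(aba^{-1},a)$. This is rotation about $\xi$ through $\pi+\Phi$, because its square is conjugation by $ab$ and at $\alpha=0$ it swaps the labels. So the nonabelian representations correspond to the solutions with $\gamma>0$ of
$$\Psi:=n\psi+\Phi=(2r+1)\pi,\qquad r\in\mathbb Z.$$
Put $t=N\alpha$. Then $\Psi=4\pi t\cos\gamma+O(1/n)$, and this estimate may be differentiated in $t$ and $\gamma$. Since $\Psi$ is even in $\gamma$,
$$\partial_\gamma\Psi=-\big(4\pi t+O(1/n)\big)\sin\gamma .$$
The solution set therefore consists of graphs $t=t_r(\gamma)$ for $0\le r<2\tau$, with
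$$t_r(\gamma)=\frac{2r+1}{4\cos\gamma}+O(1/n),\qquad t_r'(\gamma)=\Big(\frac{2r+1}{4\cos^2\gamma}+O(1/n)\Big)\sin\gamma .$$
An abelian representation can be a limit of nonabelian ones only at a root, so $t_r(0)=N\alpha_r$. This gives the classification.

At a fixed pair, the differential of the action minus the identity is $d\Psi$ times the infinitesimal rotation about $\xi$. Since $\partial_\gamma\Psi\ne0$, its kernel is the tangent space of the conjugacy orbit. This proves nondegeneracy.

*The longitude.* The conjugating elements along the two strands of $S^n$ are $h^ne^{2\pi n\eta_1x}$ and $h^ne^{2\pi n\eta_2y}$. At a fixed pair we have $h^nxh^{-n}=y$ and $h^{2n}=-(ab)^{-1}$. The writhe not yet cancelled is $N+1$. Hence the longitude maps to
$$b\,h^ne^{2\pi n\eta_2y}\,h^ne^{2\pi n\eta_1x}\,a^{-N-1}=-e^{2\pi Bx},\qquad B=n(\eta_1+\eta_2)-(N+2)\alpha .$$
The function $B$ is even in $\gamma$, and $B=-2t+O(1/n)$ with derivatives. Along the graph $t=t_r(\gamma)$, its derivative in $\gamma$ is therefore $-(2+O(1/n))\,t_r'(\gamma)$. Integration gives (4). ∎

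## 4. Singular instantons

Let $J$ bound an immersed disc with $c$ positive double points. In proving (3) we may assume $c\le N$.

Blow up all the double points. We obtain an embedded disc $\Sigma$ in a manifold $X=B^4\#\overline{\mathbb{CP}}{}^2\#\cdots\#\overline{\mathbb{CP}}{}^2$. The coordinates $\Sigma_j$ of its homology class are $\pm2$ at the positive double points and $0$ at the negative ones. Attach a cylindrical end to obtain $X^+$.

We use $SU(2)$ connections singular along the surface, with limiting meridian holonomy $e^{2\pi i\alpha}$, where $\alpha\in I$. On the end, the anti-self-duality equation is the downward gradient flow of the Chern–Simons functional $CS_\alpha$. Its critical points are the abelian connection $\theta=\theta_\alpha$ and the $\rho_r(\alpha)$.

A *class* $a$ consists of a critical point and a homotopy class of connections on $X^+$ asymptotic to it. Its *energy* is $\kappa(a)=\frac1{8\pi^2}\int\operatorname{tr}(F\wedge F)$. Its *index* $\operatorname{ind}(a)$ is that of $d_A^*\oplus d_A^+$, using a small exponential decay weight.

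We quote the following facts from [KM1] and [KM2, §§2–3]. See [D2] for the general theory on cylindrical ends, and [DS1, E, I] for the singular theory in the presence of $\theta$. We work in classes of bounded energy, so no monotonicity assumption is needed.

**(G1) Function spaces.** Fix an orbifold metric with cone angle $2\pi/\nu$ along the surface, with $\nu$ sufficiently large for the compact interval $I$. The Fredholm theory then holds for every $\alpha\in I$. The Sobolev spaces are ordinary spaces on diagonal components and weighted spaces on off-diagonal components. They do not depend on $\alpha$, and the equations depend smoothly on $\alpha$.

Nondegeneracy of a flat connection agrees with the notion in Section 3. The Hessian at $\theta$, modulo gauge, has kernel $H^1(S^3\setminus J;\mathbb C_\omega)$, where $\omega=e^{4\pi i\alpha}$. By Lemma 1, this is $\mathbb C$ at a root and zero otherwise.

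**(G2) Index and energy.** Classes with the same limit differ by an instanton number and a monopole number $(k,l)\in\mathbb Z^2$. These change the index by $8k+4l$ and the energy by $k+2\alpha l$. On a closed pair with surface $F$, the index is
$$8k+4l-3(1-b_1+b^+)+\chi(F).$$
Under concatenation, energies add. Indices add, with an extra $1$ for each junction at a nondegenerate $\theta$.

**(G3) Perturbations.** A *datum* $\mathfrak p$ consists of a holonomy perturbation $f$ of $CS_\alpha$ and a holonomy perturbation of the equation on the compact part $X$. For the latter see [D1, Kr]. We use a Banach space of data that vanish at reducible connections, where $f$ vanishes together with its gradient.

Suppose the critical points are nondegenerate. For fixed $\alpha$, generic nearby data are *regular*: all irreducible solutions on $X^+$ and on the cylinder are transversely cut out. Transversality also holds generically for one-parameter families, and for *transition equations* on the cylinder, which interpolate between two perturbations.

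Every solution, and every consecutive part of a broken solution, has energy at least $-\varepsilon$. Here $\varepsilon\to0$ with the size of the perturbations, uniformly in $\alpha$.

**(G4) Compactness.** Suppose $(\alpha_j,\mathfrak p_j)\to(\alpha,\mathfrak p)$, and the limiting critical points are nondegenerate. A sequence of solutions in a fixed class has a subsequence converging to a solution on $X^+$, followed by finitely many nonconstant trajectories, with finitely many bubbles. Energy and index add up as in (G2). Each bubble has positive energy and contributes at least $4$ to the index. If there is no breaking or bubbling, the convergence is strong. The analogous statements hold on the cylinder and when a neck is stretched.

We comment on two points here. The compactness theorem of [KM1, Part I, §7] allows the holonomy parameter to vary. The passage to broken trajectories uses only this local compactness, the energy bound and nondegeneracy, and these are uniform near $(\alpha,\mathfrak p)$. Also, a bubble on the surface is an irreducible instanton on the round orbifold $(S^4,S^2)$. It is unobstructed by the Weitzenböck formula, so $8k+4l-1\ge0$, and hence $8k+4l\ge4$.

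**(G5) Gluing.** Regular solutions glue along nondegenerate irreducible critical points. In a one-dimensional moduli space, possibly parametrized by a neck length, each such pair of rigid solutions accounts for exactly one end.

Reducible solutions on the cylinder are flat. So, for regular data, every nonconstant trajectory has index at least $1$.

## 5. Indices and energies

Put $\kappa_0=4c\alpha^2$. Note that $\kappa_0=O(1/n)$.

**Lemma 3.** There is a unique reducible solution $A_0$ on $X^+$ of least energy, and its energy is $\kappa_0$. If $\alpha$ is not a root, its unperturbed index is $-1-\operatorname{sig}(\alpha)$.

*Proof.* The manifold $X$ is simply connected and negative definite. So reducible solutions correspond to classes $\lambda\in H^2(X;\mathbb Z)$, and have energy $\sum_j(\lambda_j+\alpha\Sigma_j)^2$. Since $\alpha<1/4$, the unique minimum is at $\lambda=0$.

Let $F\subset B^4$ be a pushed-in Seifert surface, and consider the flat abelian connection on $(B^4,F)$. When $2\alpha\nu\in\mathbb Z$, orbifold Hodge theory computes its deformation complex from a cyclic branched cover. The diagonal part has index $-1$. The off-diagonal part has $H^0=H^1=0$, and $H^+$ has complex dimension $g(F)+\frac12\operatorname{sig}(\alpha)$ [V]. The total index is $-1-2g(F)-\operatorname{sig}(\alpha)$.

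Cap off $(B^4,F)$ and $(X,\Sigma)$ with the same pair. In both cases $k=l=0$, so the closed formula in (G2) shows that the index of $A_0$ is larger by $\chi(\Sigma)-\chi(F)=2g(F)$. Finally, the index is constant between roots, and for large $\nu$ each such interval contains a value with $2\alpha\nu\in\mathbb Z$. ∎

Normalize $CS_\alpha(\theta)=0$. Represent $\rho_r(\alpha)$ by a continuous path $\theta_\alpha+b_r(\alpha)$ with $b_r(\alpha_r)=0$, and put
$$e_r(\alpha)=CS_\alpha\big(\theta_\alpha+b_r(\alpha)\big).$$
The class obtained by following $A_0$ with the straight path to $\theta_\alpha+b_r(\alpha)$ has energy $\kappa_0-e_r$.

Call a datum *good* at $\alpha$ if all critical points are nondegenerate and all classes with irreducible limit have even index. This is an open condition on $(\alpha,\mathfrak p)$. Classes with limit $\theta$ always have odd index, because the off-diagonal operator at $A_0$ is complex linear.

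The next proof uses the bifurcation picture of Herald [H] and the variation formula of Kirk and Klassen [KK].

**Lemma 4.**

1. The class just described has index $2r$.
2. $e_r'(\alpha)=\big(4+O(1/n)\big)N(\alpha-\alpha_r)$.
3. At every $\alpha\in I$, including the roots, there are arbitrarily small good regular data.

*Proof.* (1) Near $(\alpha_r,\theta)$, the extended Hessian on $\Omega^0\oplus\Omega^1$ has three small eigenvalues. The index equals a constant plus the number of these that are positive.

At $\theta_\alpha$ they are $0,\lambda,\lambda$. By Lemmas 1 and 3, the index of $A_0$ rises from $2r-1$ to $2r+1$ at $\alpha_r$. So the constant is $2r-1$, and $\lambda$ has the sign of $\alpha-\alpha_r$.

Lyapunov–Schmidt reduction, equivariant for the stabilizer $U(1)$, replaces $CS_\alpha$ by a smooth function of $(\alpha,s)$, where $s=|\zeta|^2$ and $\zeta\in\mathbb C$. Let $G(\alpha,s)$ be its derivative in $s$. Then $G(\alpha,0)$ has the sign of $\lambda$.

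By Lemma 2, $G(\alpha,\cdot)$ has no small positive zero when $\alpha\le\alpha_r$. When $\alpha$ is slightly larger than $\alpha_r$, it has exactly one, and that zero is simple. Hence $\rho_r$ is a radial maximum, and $e_r>0$ there.

At $\rho_r$, the gauge directions contribute a pair of opposite small eigenvalues. The third small eigenvalue is the radial one, which is negative. The index is therefore $2r$. It remains constant along the nondegenerate branch.

(2) Write $\theta_\alpha=\alpha\operatorname{diag}(i,-i)\varpi$, where $\varpi$ is a closed form that equals the angular form of the Seifert framing near $J$. Up to an overall sign,
$$CS_\alpha(\theta_\alpha+b)=\frac1{8\pi^2}\int\operatorname{tr}\Big(b\wedge d_{\theta_\alpha}b+\frac23\,b\wedge b\wedge b\Big).$$
Along a path of critical points, only the explicit dependence on $\alpha$ contributes to the derivative.

Let $\operatorname{diag}(i,-i)b^0$ be the diagonal part of $b$. By flatness, the diagonal part of $b\wedge b$ is $-\operatorname{diag}(i,-i)db^0$. Stokes' theorem gives
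$$e_r'=\pm\frac1{2\pi^2}\int\varpi\wedge db^0=\pm\frac1\pi\int_Jb^0=\pm2\beta_r,$$
with signs constant along the branch. Since $e_r>0$ just after $\alpha_r$, the claim follows from (4).

(3) Away from the roots the zero datum is good, by Lemma 2 and part (1).

At $\alpha_r$, choose loops generating the knot group, including a meridian. Let $H$ be the cylinder function given by the sum of the squared norms of the matrix commutators of their holonomies. It vanishes with its gradient on reducibles. Its Hessian at $\theta$ is positive on $H^1(S^3\setminus J;\mathbb C_\omega)$, because a cocycle whose linearized commutators with the meridian all vanish is a coboundary.

Repeat the reduction for $CS_{\alpha_r}-\delta H$, obtaining a derivative $G_\delta(s)$. The proof of (1) shows that $G_0(s)\le0$ for small $s\ge0$. Also $\partial_\delta G_\delta(s)<0$ near $(\delta,s)=(0,0)$. So for small $\delta>0$ we have $G_\delta<0$ on a fixed neighbourhood of $s=0$.

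Thus $\theta$ is nondegenerate and has no other critical point nearby. The remaining critical points are small deformations of $\rho_0,\dots,\rho_{r-1}$. This datum is good, and (G3) supplies regular data near it. ∎

Suppose $\alpha$ is not a root. By (G2) and Lemma 4, the unperturbed classes of index zero are the classes $a_{r,k}$, where $r$ is even, $\alpha_r<\alpha$, $k\in\mathbb Z$ and $l=-r/2-2k$. Their energies are
$$\kappa(a_{r,k})=\kappa_0-e_r-r\alpha+k(1-4\alpha).\tag{6}$$
The first three terms are $O(1/n)$. Put $a_0=a_{0,0}$. For even $r>0$, Lemmas 1 and 4 give
$$\frac d{d\alpha}\big(\kappa(a_{r,0})-\kappa(a_0)\big)=4N(\alpha_r-\alpha_0)-r+O(1/n)=r+O(1/n)>0.\tag{7}$$
So, as $\alpha$ increases, other energy levels can cross that of $a_0$ only from below.

## 6. The class $a_0$ always contains an instanton

Let $I'=[1/(2N),\tau/N]$. On this interval $\rho_0$ is nondegenerate, and $e_0$ is bounded below by some $e_*>0$. The class $a_0$ persists under small perturbations, and we keep its name.

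Call a class *admissible* if it has index zero and energy less than $\kappa_0-e_*/2$. We use only data small enough that $\varepsilon<e_*/4$.

In a broken limit of solutions in an admissible class, the piece on $X^+$ has energy less than $\kappa_0$. By Lemma 3, **that piece is irreducible**. For good regular data it therefore has nonnegative index, so no breaking or bubbling occurs. The moduli space of an admissible class $a$ is thus finite. Let $Z_{\alpha,\mathfrak p}(a)\in\mathbb Z/2$ be its number of points modulo $2$. Only finitely many of these moduli spaces are nonempty.

**Lemma 5 (stability).** Let $\mathfrak p$ be small, good and regular at $\alpha$, and let $a$ be admissible. Then $Z_{\alpha',\mathfrak p'}(a)=Z_{\alpha,\mathfrak p}(a)$ for all regular $(\alpha',\mathfrak p')$ sufficiently close to $(\alpha,\mathfrak p)$.

*Proof.* Nondegeneracy identifies the critical points and classes for nearby parameters. By (G1) and the implicit function theorem, each solution persists uniquely. By (G4) and the index count above, there are no further solutions. ∎

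**Lemma 6 (comparison).** Let $\mathfrak p,\mathfrak p'$ be sufficiently small good regular data at the same $\alpha\in I'$; the required smallness is uniform in $\alpha$. Let $a$ be an index-zero class for $\mathfrak p$ with $\kappa(a)<\kappa_0-3e_*/4$. Then
$$Z_{\alpha,\mathfrak p}(a)=\sum_{a'}Z_{\alpha,\mathfrak p'}(a')\,\mu(a',a).\tag{8}$$
The sum is over index-zero classes with $\kappa(a')\le\kappa(a)+\varepsilon$. The coefficient $\mu(a',a)$ counts the transition solutions whose concatenation with $a'$ lies in $a$.

*Proof.* Take a generic family of equations on $X^+$, parametrized by $L\in[0,\infty)$, all using $\mathfrak p$ far out on the end. At $L=0$ it is the equation for $\mathfrak p$. For large $L$ it uses $\mathfrak p'$ on $X$ and on a neck of length $L$, followed by a fixed transition to $\mathfrak p$. The solutions in the class $a$ form a one-manifold, whose boundary is counted by $Z_{\alpha,\mathfrak p}(a)$.

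First consider a limit with $L$ bounded. The piece on $X^+$ is irreducible, so its index is at least $-1$. If it ends at an irreducible critical point, its index is even and hence nonnegative, so there is no breaking or bubbling. If it ends at $\theta$, the junction and the following trajectory add at least $2$. The total index would then be positive, which is impossible.

Now let $L\to\infty$. The limit includes a transition solution. Suppose this solution is reducible, so that it is the constant $\theta$. The part before it ends at $\theta$ and has odd nonnegative index, hence index at least $1$. Passing through the transition lowers the index by at most $2$, because by (G1) at most one complex eigenvalue of the Hessian at $\theta$ is near zero. A junction and a trajectory leaving $\theta$ then add at least $2$. Again the total index is positive, which is impossible.

So the transition solution is irreducible and has nonnegative index. The limit therefore consists of exactly two pieces of index zero, joined at an irreducible critical point. The same index count shows that the relevant transition moduli spaces are finite. Counting ends with (G5) gives (8), and the energy restriction follows from (G3). ∎

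**Proposition 7.** Suppose $\alpha\in I'$ is not a root. For all sufficiently small regular data at $\alpha$, the following holds:

> $(\mathrm P_\alpha)$: $Z(a_0)=1$, and $Z(a_{r,k})=0$ whenever the unperturbed energies satisfy $\kappa(a_{r,k})<\kappa(a_0)$.

*Proof.* **Step 1: the case $\alpha<\alpha_1$.** The moduli space in the class of $A_0$ has index $1$, and $A_0$ is its only reducible point.

Near $A_0$, it is the zero set of a $U(1)$-equivariant map $\mathbb C^{j+1}\to\mathbb C^j$, modulo $U(1)$. A generic small link of $A_0$ is the zero set of a transverse section of $\mathcal O(1)^{\oplus j}$ over $\mathbb{CP}^j$. So the link has an odd number of points. After removing a neighbourhood of $A_0$, we obtain a one-manifold with an odd number of boundary points.

In a broken or bubbled limit, the piece on $X^+$ cannot be reducible. It would use all the energy $\kappa_0$, whereas bubbles and broken trajectories from $\theta$ to $\theta$ have positive energy. So each end consists of an index-zero solution on $X^+$ followed by an index-one trajectory to $\theta$.

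It follows that some class $a_{0,k}$ with energy in $[-\varepsilon,\kappa_0+\varepsilon]$ has an odd number of solutions. By (6), $k=0$. The classes with $k<0$ have negative energy and contain no solutions. This proves $(\mathrm P_\alpha)$.

**Step 2: a locally constant statement.** Fix any $\alpha_*\in I'$, possibly a root. Let $m$ be the energy of $a_0$ at $\alpha_*$.

There is an $\eta_0>0$ with the following property. For $\alpha$ near $\alpha_*$ and small data, a transition solution that ends near $\rho_0$ and has energy less than $\eta_0$ stays in a small contractible neighbourhood of $\rho_0$. Indeed, the gradient-flow energy identity makes its curvature small in $L^2$ on every unit segment of the cylinder. By Uhlenbeck compactness each slice is then close to a flat connection, and $\rho_0$ is isolated among flat connections. In particular,
$$\mu(a',a_0)\neq0\ \text{ and }\ \kappa(a_0)-\kappa(a')<\eta_0\quad\Longrightarrow\quad a'=a_0.\tag{9}$$

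Let $D$ be the set of energies at $\alpha_*$ of the unperturbed classes with index in $[-3,3]$, including those with limit $\theta$. By (G2), $D$ is a finite union of cosets of $(1-4\alpha_*)\mathbb Z$. Choose $\eta$ with $0<\eta<\min(\eta_0,e_*)/4$ such that $m$ is the only element of $D$ within $2\eta$ of $m$.

For $(\alpha,\mathfrak p)$ near $(\alpha_*,0)$, every critical point is near a flat connection for $\alpha_*$. The extended Hessian at that flat connection has kernel of dimension at most $3$. We can therefore choose an interval neighbourhood $U$ of $\alpha_*$ in $I'$, and a ball $\mathcal B$ of small data, such that every index-zero class is of one of three types:

- *low*, with energy less than $m-\eta$;
- *middle*, with energy within $\eta/4$ of $m$;
- *high*, with energy greater than $m+\eta$.

We also arrange that $a_0$ is middle, that $\varepsilon<\eta/4$, and that $U$ contains no root except possibly $\alpha_*$. For $\alpha\in U$ and good regular $\mathfrak p\in\mathcal B$, consider the statement

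> $(\mathrm Q)$: $Z(a_0)=1$, and $Z$ vanishes on all low classes.

Suppose $(\mathrm Q)$ holds for $(\alpha,\mathfrak p)$, and let $\mathfrak p'\in\mathcal B$ be another good regular datum at $\alpha$. In (8), only low classes contribute to a low class. Applying (8) with $\mathfrak p$ and $\mathfrak p'$ interchanged shows that $Z_{\alpha,\mathfrak p'}$ vanishes on low classes.

Only low and middle classes contribute to $a_0$. So (8) and (9) give
$$1=Z_{\alpha,\mathfrak p}(a_0)=Z_{\alpha,\mathfrak p'}(a_0)\,\mu(a_0,a_0).$$
Hence $(\mathrm Q)$ holds for $(\alpha,\mathfrak p')$.

Thus the truth of $(\mathrm Q)$ depends only on $\alpha$. By Lemma 4(3) it is defined for every $\alpha\in U$, and by Lemma 5 it is locally constant. It is therefore constant on $U$.

**Step 3: propagation.** Let $\alpha_*$ be the supremum of those $\alpha\in I'$ such that $(\mathrm P)$ holds at every non-root of $I'$ up to $\alpha$. By Step 1, $\alpha_*\ge\alpha_1>1/(2N)$. Choose $U$ as in Step 2.

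At a non-root $\alpha<\alpha_*$ in $U$, the statement $(\mathrm P_\alpha)$ implies $(\mathrm Q)$. So $(\mathrm Q)$ holds throughout $U$.

Now let $\alpha\ge\alpha_*$ be a non-root in $U$. By (6), a middle class other than $a_0$ has the form $a_{r,0}$ with $r>0$. By continuity and the choice of $\eta$, its energy at $\alpha_*$ equals $m$; if $\alpha_r=\alpha_*$, this is meant as a limit. By (7), its energy at $\alpha$ is at least that of $a_0$.

So every class with energy less than that of $a_0$ is low, and $(\mathrm Q)$ implies $(\mathrm P_\alpha)$. It follows that $\alpha_*$ is the right endpoint of $I'$, and that $(\mathrm P)$ holds there as well. ∎

**Proof of (3).** Take $\alpha=\tau/N$, which is not a root. By Proposition 7, the class $a_0$ contains solutions for arbitrarily small data. By (G3), its unperturbed energy is nonnegative, so $4c\alpha^2\ge e_0(\alpha)$. Integrating Lemma 4(2) gives
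$$\frac{4c\tau^2}{N^2}\ \ge\ e_0(\tau/N)=\frac2N\Big(\tau-\frac14\Big)^2+O(n^{-2}).$$
Since $N=2\ell n$, this is (3). Theorems B and A follow. ∎
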